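\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sI}{\mathsf I}
\newcommand{\sO}{\mathsf O}
\newcommand{\sP}{\mathsf P}
\newcommand{\ngl}{\mathrm{neg}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}

\title[The Einstein relation in a one dimensional Rayleigh gas]
{The Einstein relation at fixed mass in a one dimensional Rayleigh gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{AMS 2020 {\it subject classifications}. Primary 82C05, 82C70;
secondary 60K35, 60G55.}

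\begin{document}

\begin{abstract}
A molecule of mass $M$ is pulled by a constant force $F$ through an
infinite one dimensional ideal gas of unit masses, with Maxwellian
velocities at unit temperature. Collisions are elastic and all
recollisions are kept. For every fixed $M>1$ we prove the Einstein
relation, with time sent to infinity before the force is sent to zero:
the displacement at time $t$, divided by $Ft$, approaches in $L^1$ the
diffusion coefficient of the unforced molecule.
\end{abstract}

\maketitle

\section{Introduction}

A point particle of mass $M$, the {\it molecule}, moves on the real line
under a constant force $F$. The line is filled with an ideal gas of point
particles of mass one. Gas particles do not feel the force and pass freely
through each other, but they collide elastically with the molecule. With
$\gamma=(M-1)/(M+1)$, a collision changes the velocity $V$ of the molecule
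and the velocity $v$ of the gas particle into
\begin{equation}\label{coll}
V'=\gamma V+(1-\gamma)v,\qquad v'=(1+\gamma)V-\gamma v .
\end{equation}
A configuration is a pair $\omega=(V,\xi)$, where $\xi$ is the set of
points $(x,v)$ describing the gas, positions being measured from the
molecule. The initial configuration has the Gibbs law $\mu$. That is, $V$
is centered Gaussian with variance $1/M$, and $\xi$ is an independent
Poisson process with intensity
\[
m(dx\,dv)=\phi(v)\,dx\,dv,\qquad \phi(v)=(2\pi)^{-1/2}e^{-v^2/2}.
\]
There is no other randomness. This system is known as the Rayleigh gas. We
write $V_t$ for the velocity of the molecule at time $t$, and
$Q_t=\int_0^tV_s\,ds$ for its displacement.

Einstein's relation predicts that a small force produces, in the long run,
a velocity equal to the force times the diffusion coefficient at $F=0$. We
prove it for every molecule heavier than the gas particles.

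\begin{theorem}\label{thm1} (Einstein relation) Let $M>1$. There is a
constant $D$, $0<D<\infty$, such that $\E[Q_t^2]/t\to 2D$ as $t\to\infty$
when $F=0$, and
\begin{equation}\label{einstein}
\lim_{F\to0}\ \limsup_{t\to\infty}\ \E\left|\frac{Q_t}{Ft}-D\right|=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2} (Green--Kubo formula) Let $M>1$ and $F=0$. Then
\[
D=\lim_{T\to\infty}\int_0^\infty e^{-t/T}\,\E[V_0V_t]\,dt .
\]
\end{theorem}

In particular, the upper and lower limits of $\E[Q_t]/t$ both equal
$DF+o(F)$. By scaling, at any density and inverse temperature $\beta$ the
mobility is $\beta$ times the diffusion coefficient. We do not prove that
$Q_t/t$ converges for a fixed $F\ne0$, and we do not treat $M\le1$.

Most of the literature on this model concerns $F=0$. For $M=1$ it was
solved by Harris \cite{Ha} and Spitzer \cite{Sp}. Holley \cite{Ho}, D\"urr,
Goldstein and Lebowitz \cite{DGL}, and Sz\'asz and T\'oth \cite{ST2}
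obtained limit theorems in which $M$ grows with the time scale. For fixed
$M$, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST1}
showed that the limit points of $\E[Q_t^2]/t$ lie in
$[\sqrt{\pi/8},\sqrt{2/\pi}]$; see \cite{BTT} for a survey. These bounds do
not give the existence of $D$, so we establish it along the way.

For the driven molecule at fixed mass, the Einstein relation was observed
in simulations by Boldrighini, Cosimi and Frigio \cite{BCF}. Boldrighini
and Soloveitchik \cite{BS1,BS2} proved it, together with the existence of a
drift, for a vertical rod moving horizontally in a planar gas. There the
vertical motion carries the particles away from the rod and cuts off
recollisions. In the one dimensional model of \cite{PSV} they are cut off
by giving the particles finite lifetimes. General accounts of the relation
are \cite{FGL} and \cite{LR}; in the latter, time is of order $F^{-2}$.
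With the limits in the order (\ref{einstein}), the relation is known for
several stochastic models. Examples are a tagged particle in symmetric
exclusion in dimension at least three, treated by Loulakis \cite{Lo} with
relative entropy, and reversible diffusions in a random environment
\cite{GMP}.

The obstacle on the line is memory. Particles cannot get around the
molecule, and the Maxwellian gives weight to arbitrarily small velocities.
For each dyadic $t$, one expects of order one particle which has already
collided and will collide again after a time of order $t$. So one cannot
expect the system ever to start afresh. Moreover, at times $t\gg F^{-2}$
its law is far from $\mu$, and equilibrium estimates do not apply directly.

We treat fast and slow particles differently. First we confine the driven
trajectory, uniformly in time, to a cone in space-time. A fast particle
outside this cone is relevant to the past or to the future, but not to
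both. Separation by a straight line which is never crossed also underlies
the renewal structures of \cite{SZ} and \cite{CQR}; here it disposes only
of the fast particles. Next we prove a Poincar\'e inequality for what
remains. Three fast particles can sweep a small interval clean and then
leave, and this is where the deterministic dynamics loses information.
Since the entropy produced per unit time is $F$ times the velocity, the
driven state turns out to be close to $\mu$ in a window of length $r$, with
an error of about $rF$. On the time scale $T=r^2$ this alone would give an
error of about $F$ in the velocity, which is not enough. We gain a power of
$T$ by showing that the slow particles have little influence on the
expected displacement. This is an estimate of the kind used by Maxwell and
Woodroofe \cite{MW}. Its proof uses the representation of $Q_t$ through
incoming and outgoing particles, an idea due to \cite{SS,ST1}.

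Section 2 fixes the notation. Section 3 states the three main estimates and
contains the entropy argument. Theorems \ref{thm1} and \ref{thm2} are
deduced in Section 4. The estimates are proved in Section 5, and the
dynamics is constructed in Section 6. The letters $C$ and $c$ stand for
positive constants which may depend on $M$ and change from line to line. A
constant $C$ used as an exponent is absolute.

\section{Setup and preliminary definitions}

From now on $M>1$, so that $0<\gamma<1$. The symbols $\PP$, $\E$, $\Var$
and $\|\cdot\|$ refer to $\mu$ and $L^2(\mu)$. By (\ref{coll}),
$v'-V'=V-v$. If the particle is on the right of the molecule, then
$v<V'<V<v'$, and the inequalities are reversed if it is on the left. So
velocities on the right can only increase, and those on the left can only
decrease. We also get a {\it maximum principle}: if all particles hitting
from the left during $[s,t]$ arrive with velocity at most $w$, then
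\[
V_t\le\max\{V_s,w\}+|F|(t-s).
\]
The symmetric lower bound holds as well. Let $S_t\omega=(V_t,\xi_t)$ be the
flow. The following is proved in Section \ref{construction}.

\begin{proposition}\label{dyn}
Let $|F|\le1$. Almost surely $S_t$ is defined for all $t\in\mathbb R$, with
finitely many collisions in bounded intervals. For measurable $H\ge0$,
\begin{equation}\label{kawasaki}
\E[H\circ S_t]=\E\big[He^{-FQ_{-t}}\big].
\end{equation}
For $t,y\ge0$,
\begin{equation}\label{vtail}
\PP\Big[\sup_{|s|\le t}|V_s|>y+|F|t\Big]\le C(1+t)^2e^{-y^2/4}.
\end{equation}
For each $t$, $\E[V_0V_t]$ is continuous in $F$ at $F=0$.
\end{proposition}

Identity (\ref{kawasaki}) is known as Kawasaki's formula. It shows that
\[
U_tg:=e^{-FQ_{-t}/2}\,g\circ S_{-t}
\]
is a unitary group on $L^2(\mu)$. Reversing all velocities preserves $\mu$
and turns $Q_t$ into $Q_{-t}$. Reflecting space preserves $\mu$ and changes
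the sign of $F$.

\subsection{Lines}
We identify $(x,v)$ with the line $t\mapsto x+vt$. For a set $\sD$ of
lines, $\cA(\sD)$ is the $\sigma$-field generated by $V$ and $\xi\cap\sD$.
We will use four facts.

\smallskip
\noindent (L1) Adding or removing lines which do not meet the trajectory
of the molecule during an interval $I\ni0$ does not change the trajectory
on $I$.

\smallskip
\noindent (L2) Let $\sD$ contain all lines which meet a given space-time
region. The event that the trajectory on $I$ stays in the region, and the
trajectory on this event, are $\cA(\sD)$-measurable. This follows from (L1).

\smallskip
\noindent (L3) By (\ref{coll}), the trajectory determines the incoming and
the outgoing line at each collision. Thus the trajectory on $I$ determines
the motion during $I$ of all particles which collide in $I$. Also, given
the trajectory and a set of lines, the occupied lines of that set at the
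two ends of $I$ determine each other.

\smallskip
\noindent (L4) Given the trajectory on $[0,t]$, the particles which have
not yet collided form a Poisson process with intensity $m$ on the lines
which have not met it. This is the strong Markov property for stopping sets
\cite{Z}. Hence first collisions have as compensator the $m$-measure of the
lines met.

\smallskip
Put $\nabla_zH(\omega)=H(\omega+z)-H(\omega)$, where $\omega+z$ has the
point $z$ added. From \cite{LP} we use Mecke's formula,
\[
\int\E[H(\omega+z,z)]\,m(dz)=\E\sum_{z\in\xi}H(\omega,z),
\]
its version for several points, and the Poincar\'e inequality
$\E\Var(H|V)\le\int\|\nabla_zH\|^2\,m(dz)$.

\subsection{Scales}
Let $T$ be a large parameter and set
\[
\lambda=\log T,\quad A=\lambda^{1/4},\quad \tau=\lambda^{10},\quad
u=\lambda^{11},\quad J=\lfloor\lambda^2\rfloor,\quad T_1=\lambda^2T .
\]
Inequalities are asserted for $T$ large enough, independently of $F$. A
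quantity is {\it negligible}, and is written $\ngl$, if it is $O(T^{-K})$
for every $K$, uniformly in $F$ and in the times involved. Except in
Proposition \ref{cone}(a), we assume
\begin{equation}\label{small}
|F|\le T^{-K_0}.
\end{equation}
Here $K_0$ is an absolute constant, so large that every term $|F|T^C$ met
below is at most $T^{-2}$. By (\ref{vtail}), off a negligible event
$|V_t|\le\lambda$ for all $|t|\le 2T^2$. So by (\ref{kawasaki}), for
$|t|\le 2T^2$ the map $S_t$ changes probabilities by a factor $1+O(|F|T^3)$
and a negligible additive term. We call this {\it almost invariance}.

A point is {\it fast} if $|v|>A$, and {\it moderate} otherwise. The
moderate part of $\xi$ is denoted by $\xi^\circ$. The distant incoming and
outgoing fast lines are
\[
\sI=\{|v|>A,\ x/v<-\tau\},\qquad \sO=\{|v|>A,\ x/v>\tau\},
\]
and $\sB$ is the complement of $\sI\cup\sO$. We also need
\begin{gather*}
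\sP=\{|v|\le1/\lambda\}\cup\{x/v\ge-\tau\},\qquad
\sB_1=\{|v|\le1/\lambda\}\cup\{|x/v|\le\tau\},\\
\sB_0=\{|xv|\le\lambda^7,\ |x|\le\lambda^5\sqrt T\}.
\end{gather*}
Note that $\sB_0\subset\sB_1\subset\sB\cap\sP$.

\subsection{Discounted displacement}
Define
\[
G=T^{-1/2}\int_0^{T_1}e^{-t/T}V_t\,dt
\]
if $|Q_t|\le\lambda^2\sqrt t$ for all $0\le t\le T_1$, and $G=0$ otherwise.
Integration by parts gives $|G|\le C\lambda^2$. Let $\sD_+$ be the set of
lines with $|x+vt|\le\lambda^2\sqrt t$ for some $t\in[0,T_1]$. By (L2), $G$
is $\cA(\sD_+)$-measurable. Note that
\begin{equation}\label{parabola}
|x+vt|\le\lambda^2\sqrt t\ \hbox{ for some }t\ge0
\qquad\Longrightarrow\qquad xv\le\lambda^4 .
\end{equation}
Let $\sD_-$ be the set of lines with $|x-vt'|\le\rho(t')$ for some
$t'\ge0$, where
\[
\rho(t)=\lambda^3\big(\sqrt t+t/T\big).
\]
A line in $\sD_+\cap\sD_-$ has $|v|(t+t')\le\lambda^2\sqrt t+\rho(t')$. So
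$|v|\le3\lambda^3/\sqrt t$ and $|x|\le4\lambda^3\sqrt t$, and the line
belongs to $\sB_0$. Since disjoint parts of $\xi$ are independent,
\begin{equation}\label{psi0}
\Psi_0:=\E[G\,|\,\cA(\sB_0)]=\E[G\,|\,\cA(\sD_-\cup\sB_0)].
\end{equation}

\section{The decoupling structure}

The first estimate controls the driven system at all times. Given a
constant $a$, the {\it cone} is the set of $(t,y)$ with
$|y|\le2a|t|+\lambda^5$. A configuration is {\it calm} if $|V|\le A$ and it
has no fast point in $\sB$. Let $\cC$ be the event that the trajectory
stays in the cone during $[0,Ju]$ and more than half of the configurations
$S_{ju}\omega$, $1\le j\le J$, are calm.

\begin{proposition}\label{cone}
There are $a\ge3$ and $F_0>0$ such that the following hold uniformly in
$s_*\ge0$.
\begin{itemize}
\item[a)] If $|F|\le F_0$, then off a negligible event
\[
|Q_s-Q_{s'}|\le a(s-s')+\log^5(T+|s-s_*|)\qquad\hbox{for all }0\le s'\le s.
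\]
\item[b)] Under (\ref{small}), $\PP[S_{s_*}\omega\notin\cC]$ is negligible.
\end{itemize}
\end{proposition}

By part (a), off a negligible event the trajectory of $S_{s_*}\omega$ stays
in the cone during $[-s_*,\infty)$. Letting $T$ vary in (a), we also get,
for every $p<\infty$,
\begin{equation}\label{moments}
\sup_{s\ge0}\ \E\Big[\sup_{0\le t'\le t}|Q_{s+t'}-Q_s|^p\Big]\le C_p(1+t)^p .
\end{equation}
Lines of $\sI$ miss the past half of the cone, and lines of $\sO$ miss its
future half. If the trajectory stays in the cone, lines of $\sO$ are also
in $\sO$ at the times $ju$. Hence $\cC\in\cA(\sB\cup\sI)$.

The second estimate says that a nearly invariant function of the lines in
$\sB$ hardly depends on the surroundings of the molecule.

\begin{proposition}\label{poincare}
Fix $\epsilon>0$ and $K<\infty$. Let $g\in L^2(\mu)$ be
$\cA(\sB)$-measurable, and let $\lambda^{15}\le r\le T^3$. Denote by
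$\bar g_r$ the conditional expectation of $g$ given the moderate points
with $|x|>r$. Then
\[
\|g-\bar g_r\|^2\le T^\epsilon r^2\Delta+2\,\E[g^2;\cC^c],
\qquad \Delta:=\|U_ug-g\|^2+(F^2+T^{-K})\|g\|^2 .
\]
\end{proposition}

The third estimate bounds the influence of the lines which can meet both
the past and the future of the molecule.

\begin{proposition}\label{memory} Assume (\ref{small}).
\begin{itemize}
\item[a)] Off a negligible event,
\begin{equation}\label{holder}
|Q_t-Q_s|\le\lambda^2|t-s|^{1/2}\qquad\hbox{for all }s,t\in[-T^2,T^2].
\end{equation}
\item[b)] There is a constant $\delta\in(0,1)$ such that
$\Var\Psi_0\le T^{-\delta}$.
\end{itemize}
\end{proposition}

These three propositions are proved in Section \ref{estimates}. We now use
the first two to compare the driven state with $\mu$.

Let $F>0$ be small and $T=F^{-1/K_0}$. Put $b=\lceil F^{-3}\rceil$,
$\ell=bu$ and $t_n=n\ell$. For $0\le i<n$ let $\chi_i\in\{0,1\}$ be
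determined by the trajectory on $[0,i\ell]$. Fix $\theta\in[0,u)$ and put
$s_k=\theta+ku$. For $k$ in the block $ib\le k<(i+1)b$, define
$\varphi_k\ge0$ by
\[
\E[\varphi_k^2H]=\E[\chi_i\,H\circ S_{s_k}].
\]
By (\ref{kawasaki}), $\varphi_k$ is a function of the trajectory on
$[-s_k,0]$. Write $\langle\cdot\rangle$ for the average over $0\le k<nb$,
and set
\[
\nu(H)=\big\langle\E[\varphi_k^2H]\big\rangle,\qquad
\cD=F\,\E[Q_{t_n}]/t_n+F^2 .
\]
The quantity $F\E[Q_t]$ is the relative entropy of the law of $S_t\omega$
with respect to $\mu$. So $\cD\ge F^2$, and negligible terms are at most
$\cD$.

\begin{proposition}\label{local}
Fix $\epsilon>0$ and let $\lambda^{15}\le r\le T^3$. Let $H$ be bounded and
$\cA(\sB\cup\sI)$-measurable, and suppose it does not depend on the
moderate points with $|x|>r$. Then, uniformly in $n$, $\theta$ and
$(\chi_i)$,
\[
|\nu(H)-\nu(1)\E H|\le T^\epsilon\Big(r\sqrt{\cD\Var H}
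+r^2\cD\,\|H\|_\infty\Big).
\]
\end{proposition}

\begin{proof}
For $\varphi\ge0$ and a $\sigma$-field $\cG$, put
$\Pi_\cG\varphi=\E[\varphi^2|\cG]^{1/2}$ and
$\Ent\varphi=\E[\varphi^2\log\varphi^2]$. By Minkowski's inequality,
$\Pi_\cG$ does not increase $L^2$ distances. Relative entropy dominates the
squared Hellinger distance, so for $\cG\subset\cG'$,
\begin{equation}\label{hell}
\|\Pi_{\cG'}\varphi-\Pi_\cG\varphi\|^2\le
\Ent\Pi_{\cG'}\varphi-\Ent\Pi_\cG\varphi .
\end{equation}

{\it Step 1: entropy balance.} Take
$\cG=\sigma(\xi^\circ;V_t,\,t\ge0)$ and
$\cG'=\sigma(\xi^\circ;V_t,\,t\ge-u)$. By (L3), the $\cG'$-measurable
functions are the $\cG$-measurable ones composed with $S_{-u}$. Since
$Q_{-u}$ is $\cG'$-measurable, (\ref{kawasaki}) gives
\begin{equation}\label{commute}
\Pi_{\cG'}U_u\varphi=U_u\Pi_\cG\varphi,\qquad
\Ent U_u\Pi_\cG\varphi=\Ent\Pi_\cG\varphi+F\,\E[\varphi^2Q_u].
\end{equation}
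Put $\psi_k=\Pi_\cG\varphi_k$ and
$d_k=\|\Pi_{\cG'}\varphi_k-\psi_k\|\le2$. Let $e_k$ be the value of
$\Ent\psi_k$ when all the $\chi_i$ equal one. Then
$0\le e_k\le F\E[Q_{s_k}]$.

Inside a block, $\varphi_{k+1}=U_u\varphi_k$. Apply (\ref{hell}) and
(\ref{commute}) to $b$ successive steps from $\varphi_{ib}$, and sum. Do
the same with $1-\chi_i$ in place of $\chi_i$, and add the two
inequalities. When a probability density is split into two nonnegative
parts, the sum of their entropies is at most the original entropy, and at
least that entropy minus $\log2$. We obtain
\[
\sum_{ib<k<(i+1)b}d_k^2\le e_{ib}-e_{(i+1)b}+\log2
+F\,\E[Q_{s_{(i+1)b}}-Q_{s_{ib}}].
\]
Summing over $i$, and using (\ref{moments}) and $1/b\le F^3$, we get
$\langle d_k^2\rangle\le Cu\cD$.

{\it Step 2: passage to $\sB$.} Write $\Pi$ for $\Pi_{\cA(\sB\cup\sI)}$,
and let $g_k=\Pi_{\cA(\sB)}\varphi_k$. We use $\approx$ for a negligible
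$L^2$ distance. Let $k\ge1$, and let $E^-$, $E^+$, $E'$ be the events that
the trajectory stays in the cone during $[-s_k,0]$, $[0,\infty)$,
$[-u,\infty)$. By Proposition \ref{cone}, their complements have negligible
measure under $\varphi_k^2\mu$.

By (L2), $\varphi_k1_{E^-}$ does not depend on $\xi\cap\sI$. Hence
\begin{equation}\label{fresh}
\Pi\varphi_k\approx g_k .
\end{equation}
Next, $E^+\in\cG$, and by (L2) $\psi_k1_{E^+}$ does not depend on
$\xi\cap\sO$. Hence $\Pi\psi_k\approx\psi_k$. Finally, on $E'\in\cG'$ every
fast line with $x/v\le\tau$ crosses the trajectory during $[-u,\infty)$. So
by (L3), $H'1_{E'}$ is $\cG'$-measurable whenever $H'$ is
$\cA(\sB\cup\sI)$-measurable. Hence
$\Pi\varphi_k\approx\Pi\,\Pi_{\cG'}\varphi_k$. Together these relations give
\[
\|g_k-\psi_k\|\le d_k+\ngl .
\]
Inside a block, $\|U_u\psi_k-\psi_{k+1}\|=d_{k+1}$ by (\ref{commute}). So
$\|U_ug_k-g_{k+1}\|\le d_k+2d_{k+1}+\ngl$. For
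$g=\langle g_k^2\rangle^{1/2}$, Minkowski's inequality and Step 1 now give
\[
\|U_ug-g\|^2\le Cu\cD,\qquad \|g\|\le1 .
\]

{\it Step 3: conclusion.} By (\ref{fresh}), $\nu$ and $g^2\mu$ differ
negligibly in total variation on $\cA(\sB\cup\sI)$. So $\E[g^2;\cC^c]$ is
negligible by Proposition \ref{cone}(b). Proposition \ref{poincare} with
$K=2K_0$ gives $\|g-\bar g_r\|^2\le T^{\epsilon/2}r^2\cD$. We may assume
that $\E H=0$. Since $H$ and $\bar g_r$ are independent,
\[
\E[g^2H]=2\E[(g-\bar g_r)\bar g_rH]+\E[(g-\bar g_r)^2H],
\qquad \|\bar g_rH\|\le\|H\|.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Limit theorems}

Let
\[
D_F(T)=\int_0^\infty e^{-t/T}\,\E[V_0V_t]\,dt .
\]
Expand the exponential in (\ref{kawasaki}) on the event
$|Q_{-t}|\le\lambda t$, and use time reversal. For $0\le t\le T_1$ this
gives
\[
\E[V_t]=F\int_0^t\E[V_0V_s]\,ds+O(F^2T^C)+\ngl .
\]
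Therefore
\begin{equation}\label{response}
\E G=F\sqrt T\,D_F(T)+O(F^2T^C)+\ngl .
\end{equation}
In particular $|\E G|\le1/T$.

\subsection{Green--Kubo formula}
Let $G^-$ be $-G$ evaluated after reversing all velocities. It is
$\cA(\sD_-)$-measurable. Off a negligible event it equals
$T^{-1/2}\int_0^{T_1}e^{-s/T}V_{-s}\,ds$. By almost invariance,
\[
T\,\frac{d}{dT}D_F(T)=\frac1T\int_0^\infty\!\!\int_0^\infty
e^{-(s+t)/T}\,\E[V_0V_{s+t}]\,ds\,dt=\E[G^-G]+O(1/T).
\]
By (\ref{psi0}) and Proposition \ref{memory},
$|\E[G^-G]|=|\E[G^-\Psi_0]|\le C\lambda^2T^{-\delta/2}$. So there is a
$T_0$, independent of $F$, such that
\[
|D_F(T)-D_F(T')|\le C\,T'^{-\delta/3}\qquad\hbox{for }
T_0\le T'\le T\le|F|^{-1/K_0}.
\]
For $F=0$ this shows that $D:=\lim_{T\to\infty}D_0(T)$ exists. For fixed
$T'$, Proposition \ref{dyn} gives $D_F(T')\to D_0(T')$ as $F\to0$. Hence
also
\begin{equation}\label{DF}
\lim_{F\to0}D_F\big(|F|^{-1/K_0}\big)=D .
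\end{equation}

\subsection{The variance and its non-degeneracy}
Let $F=0$. Lemma \ref{decomp} below, with $t=T$, shows that the limit
points of $\|Q_t\|/\sqrt t$ lie between $\sigma_+-\sigma_->0$ and
$\sigma_++\sigma_-$. In particular $\|Q_t\|\le C\sqrt t$ for all $t$. By
stationarity, the functions $t\mapsto\|Q_{Tt}\|/\sqrt T$ are then
uniformly H\"older continuous. For $s>0$,
\[
\int_0^\infty e^{-t/s}\,\frac{\E[Q_{Tt}^2]}{T}\,dt=2s^2D_0(sT)
\longrightarrow 2Ds^2 .
\]
By uniqueness of Laplace transforms, every subsequential limit of
$\E[Q_{Tt}^2]/T$ equals $2Dt$. Thus $\E[Q_t^2]/t\to2D$ and $D>0$. This
proves Theorem \ref{thm2} and the first assertion of Theorem \ref{thm1}.

\subsection{Einstein relation}
By reflection we may take $F>0$. We use the notation of Proposition
\ref{local}.

We first show that the past of the driven molecule usually stays within the
envelope $\rho$. Let $\mathcal H$ be the event that the inequality in
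(\ref{holder}) holds for $s,t\in[0,T^2]$. By (L2) and (\ref{parabola}),
Proposition \ref{local} applies to its indicator with $r=T^3$. Taking all
$\chi_i=1$ gives
\begin{equation}\label{rough}
\big\langle\PP[S_{s_k}\omega\notin\mathcal H]\big\rangle\le T^7\cD .
\end{equation}
Put
\[
d(s)=1(S_s\omega\notin\mathcal H)\Big(1+\sup_{0\le t\le T^2}|Q_{s+t}-Q_s|\Big).
\]
By (\ref{rough}), Proposition \ref{cone}(a) and (\ref{moments}),
$\langle\E d(s_k)\rangle\le T^C\cD$. Let $T_2=u\lfloor T^2/u\rfloor$.
Suppose that $\omega\in\mathcal H$ and that
\begin{equation}\label{maximal}
\sum_{i=1}^{I}d(s_k-iT_2)<I\qquad\hbox{for all }1\le I\le s_k/T_2 .
\end{equation}
Cutting $[0,s_k]$ into intervals of length $T_2$, starting from its right
end, we find
\begin{equation}\label{envelope}
|Q_{s_k-t}-Q_{s_k}|\le\rho(t)\qquad\hbox{for all }0\le t\le s_k .
\end{equation}
By the Hardy--Littlewood maximal inequality, (\ref{maximal}) fails for at
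most $C\sum_kd(s_k)$ indices $k$. So the average probability that
(\ref{envelope}) fails is at most $T^C\cD$.

By (L2), the restriction of $\varphi_k^2$ to the event that
$|Q_{-t}|\le\rho(t)$ for all $t\le s_k$ is $\cA(\sD_-)$-measurable. Hence
(\ref{psi0}) gives $|\nu(G)-\nu(\Psi_0)|\le T^C\cD$. Now apply Proposition
\ref{local} to $\Psi_0$, with $r=\lambda^5\sqrt T$ and $\epsilon=\delta/8$.
By Proposition \ref{memory} and (\ref{response}),
\begin{equation}\label{nuG}
\big|T^{-1/2}\nu(G)-\nu(1)FD_F(T)\big|\le T^{-\delta/4}\sqrt\cD+T^C\cD .
\end{equation}

Let $\tilde G=T^{-3/2}\int_0^\infty e^{-t/T}Q_t\,dt$ be the untruncated
version of $G$. By (\ref{rough}), Proposition \ref{cone}(a) and
(\ref{moments}), we may replace $G$ by $\tilde G$ in (\ref{nuG}). Moreover,
\[
\int_s^{s'}\tilde G\circ S_t\,dt=\sqrt T\,(Q_{s'}-Q_s)
+T\,(\tilde G\circ S_{s'}-\tilde G\circ S_s).
\]
The last term is $O(T^2)$ in $L^1$, and $T^2/\ell\le F^2$. Put
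$\eta_i=Q_{(i+1)\ell}-Q_{i\ell}-FD_F(T)\ell$. Averaging (\ref{nuG}) over
$\theta\in[0,u)$, we get
\begin{equation}\label{final}
\Big|\frac1{t_n}\sum_{i<n}\E[\chi_i\eta_i]\Big|
\le T^{-\delta/4}\sqrt\cD+T^C\cD .
\end{equation}

First take all $\chi_i=1$. Then (\ref{final}) and (\ref{DF}) give
\[
\cD\le CF^2+F\sqrt\cD+FT^C\cD ,
\]
so $\cD\le CF^2$. The right side of (\ref{final}) is therefore at most
$CFT^{-\delta/4}$.

Next, let $\bar\eta_i$ be the conditional expectation of $\eta_i$ given the
trajectory on $[0,i\ell]$. Take $\chi_i=1(\bar\eta_i>0)$, and then
$\chi_i=1(\bar\eta_i\le0)$. This gives
$\sum_{i<n}\E|\bar\eta_i|\le CFT^{-\delta/4}t_n$. By (\ref{moments}), the
martingale $\sum_{i<n}(\eta_i-\bar\eta_i)$ has $L^2$ norm $O(\ell\sqrt n)$.
Using (\ref{moments}) once more between the times $t_n$, we conclude that
\[
\limsup_{t\to\infty}\ \E\left|\frac{Q_t}{Ft}-D_F(T)\right|\le CT^{-\delta/4}.
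\]
Together with (\ref{DF}), this proves (\ref{einstein}).

\section{Estimates for the decoupling structure}\label{estimates}

\subsection{Bounds on the driven trajectory}

\begin{proof}[Proof of Proposition \ref{cone}(a)]
Define the envelopes
\[
R_s=\max_{0\le t\le s}\{Q_t-a(s-t)\},\qquad
L_s=\min_{0\le t\le s}\{Q_t+a(s-t)\},
\]
and let $W=R-L$ and $\Lambda(s)=\log^2(T+|s-s_*|)$. It is enough to show
that $W_s<\Lambda(s)^{5/2}$ for all $s$. Almost everywhere, $\dot R=V$ when
$Q=R$, and $\dot R=-a$ otherwise. Likewise $\dot L=V$ when $Q=L$, and
$\dot L=a$ otherwise. Put $p=\int_a^\infty\phi$ and $F_0=p$.

When $Q=R$, the lines through the molecule with velocity below $-a$ have
not met the trajectory before. Let $Y_s$ be the sum of $\min\{V^+/a,1\}$
over the first collisions with such lines, at times in $[0,s]$ when $Q=R$.
Here $V$ is taken before the collision. By (L4), $Y$ has a compensator
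$\bar Y$ with
\[
d\bar Y\ge 1(Q=R)\min\{V^+/a,1\}(V+a)\,p\,dt\ge p\,1(Q=R)\,V^+dt .
\]
Off a negligible event, $|V_0|\le\Lambda(0)$ and the following two
statements hold for all integers $k\ge0$.

\smallskip
\noindent(i) $Y_s-Y_k\ge\frac12(\bar Y_s-\bar Y_k)-\Lambda(k)$ for all $s\ge k$.

\smallskip
\noindent(ii) Let $l\ge1$ and $|j|\le\Lambda(k)^3$ be integers. Consider
the particles with velocity $w>a$ which have not collided by time $k$ and
which lie at that time in $[Q_k+j-1-(w-a)l,\,Q_k+j]$. Their velocities add
up to at most $C_0pl+2a\Lambda(k)$, where $C_0$ is absolute.

\smallskip
Statement (i) holds because $e^{-Y+\bar Y/2}$ is a supermartingale.
Statement (ii) follows from (L4) and the exponential Chebyshev inequality,
since
\[
\int_a^\infty(e^{w/a}-1)(1+(w-a)l)\,\phi(w)\,dw\le C+Cpl/a
\]
with an absolute $C$. The total failure probability is at most
$C\sum_k\Lambda(k)^3e^{-\Lambda(k)}$, which is negligible.

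Suppose that $s$ is the first time with $W_s=\Lambda(s)^{5/2}$. This
barrier has slope at most one in absolute value, while $\dot W=-2a$ when
$L<Q<R$. So by symmetry we may assume that $Q_s=R_s$. Let $\sigma$ be the
last time before $s$ with $Q=L$. Put $l=s-\sigma$, $k=\lfloor\sigma\rfloor$
and $\Lambda=\Lambda(k)$. On $(\sigma,s]$ we have
\[
Q_t>L_t=Q_\sigma+a(t-\sigma).
\]

Call a particle {\it active} if it hits from the left during $[\sigma,s]$
and has velocity $w>a$ just before $\sigma$. By the last display, every
left collision in $(\sigma,s]$ involves an active particle. Since
$Q_\sigma=L_\sigma$, an active particle has not collided before $\sigma$.
At time $\sigma$ it is within $(w-a)l$ of the molecule. So it is counted in
(ii), with $\lceil l\rceil+1$ in place of $l$ and with
$j=\lceil Q_\sigma-Q_k-a(\sigma-k)\rceil$. Here
$|j|\le2a+1+W_\sigma\le\Lambda^3$.

Consider the potential
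\[
V^++(1-\gamma)\sum_{\rm active}v^+ .
\]
By (\ref{coll}) and $v'<V<v$, it does not increase at a collision with an
active particle. It does not increase at right collisions either. At those
counted in $Y$ we have $V'\le\gamma V$, so it drops by at least
$(1-\gamma)a$ times the jump of $Y$. Just before $\sigma$ we have $V\le a$,
or $V\le\Lambda$ if $\sigma=0$. A collision at time $\sigma$ with an
inactive particle preserves this bound. The force adds at most $pl$. So,
with $\Xi=(C_0+1)pl+C\Lambda$,
\[
\sup_{[\sigma,s]}V\le\Xi,\qquad (1-\gamma)a\,(Y_s-Y_\sigma)\le\Xi .
\]
Use the first bound up to time $k+1$, and (i) afterwards. This gives
\[
\int_\sigma^s1(Q=R)V^+dt\le\Xi+\frac{2\,\Xi}{(1-\gamma)ap}+C\Lambda
\le l+C\Lambda,
\]
if $a$ is fixed large enough in terms of $M$. Consequently
\[
-l\le W_s-W_\sigma\le(1-a)l+C\Lambda ,
\]
and $l\le C\Lambda$. But then $\Lambda\le2\Lambda(s)$ and
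$\Lambda(s)^{5/2}=Q_s-L_s\le l\,\Xi\le C\Lambda(s)^2$. This is false for
large $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}(b)]
Measure time from $s_*$ and work on the event of part (a). On $[0,Ju]$ we
then have
\begin{equation}\label{lip}
|Q_t-Q_{t'}|\le a|t-t'|+2\lambda^5 .
\end{equation}
Let $N$ be the number of points at time $0$ with $|v|>A/4$ and
$\tau<-x/v\le2Ju$. Their lines miss the past half of the cone. By (L4), $N$
is dominated by a Poisson variable with mean at most $e^{-c\sqrt\lambda}$.
So $N\le\lambda$ off a negligible event.

Call a particle {\it hot} when $|v|>A/4$ and $0\le-x/v\le\tau$. By the
monotonicity of velocities, a hot particle was moving in the same
direction, at least as fast, at all earlier times. So a particle which is
hot at some time in $[0,Ju]$ is either counted in $N$ or hot at time $0$.
By (\ref{lip}), it collides within $2\tau$ of the first time it is hot.
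Also by (\ref{lip}), it cannot be hot more than $\lambda^5$ after a
collision. The times with a hot particle are thus covered by $N+1$
intervals of length $3\tau$.

Let $t=ju$, and suppose no particle is hot during $[t-u/2,t]$. By
(\ref{lip}), every interval of length $\lambda^5$ contains a time with
$V\le A/4$ and a time with $V\ge-A/4$. By the maximum principle,
$|V|\le A/3$ on $[t-u/4,t]$. By (\ref{coll}), no collision in this interval
produces a fast particle. A fast particle with $0\le x/v\le\tau$ at time
$t$ would therefore have moved freely since $t-u/4$. By (\ref{lip}) it
would have passed through the molecule, which is impossible. So the
configuration at time $t$ is calm. At most $2(N+1)<J/2$ values of $j$ are
exceptions.
\end{proof}

\subsection{Bounds on local changes}
In this subsection we prove Proposition \ref{poincare}. Assume $\|g\|=1$,
so that $\Delta\le6$. Since $U_t$ is a unitary group, for $t\in u\mathbb Z$
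with $|t|\le Ju$ we have
\begin{equation}\label{flow}
\E\big[(g\circ S_t-g)^2;\ |Q_t|\le\lambda^{14}\big]\le\lambda^C\Delta .
\end{equation}
We will place the molecule at a point $q$ of the gas $\xi$, and write
$g(q,V,\xi)$ for the value of $g$ after translation by $-q$. For each $q$
the translated configuration has law $\mu$. Let $h=T^{-\epsilon}$. Since
$\epsilon$ is arbitrary, factors $h^{-C}$ are harmless.

\begin{lemma}\label{cell}
There is a function $\Phi$ of the moderate points with $|x|>h$ such that
$\|\Phi\|\le h^{-C}$ and
\[
\int_{-h}^h\E\big[(g(q,V,\xi^\circ)-\Phi)^2;\ |V|\le A\big]\,dq\le h^{-C}\Delta .
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the event that $\xi$ has no fast point with
$|x|\le\lambda u|v|$. It is independent of $\xi^\circ$ and has probability
at least $1/2$. We work on $\mathcal N\cap\{|V|\le A\}$, with
$\omega=(q,V,\xi)$ and $|q|\le h$. There $g(\omega)=g(q,V,\xi^\circ)$, and
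by the maximum principle $|V_t|\le A+1$ for $|t|\le u$. Put
$g^\pm=g\circ S_{\pm u}$.

Fix an even $n$ with $\epsilon(n/2-1)>K+1$. We call $[-h,h]$ the {\it core}
and $[-3h,3h]\setminus[-h,h]$ the {\it rim}. Each is {\it crowded} if it
holds more than $n$ moderate points. Set
\[
\beta=\frac h{2n+4},\quad c_*=(1-\gamma)\Big(\frac\gamma2\Big)^{2n+1},\quad
W_2=C_nA,\quad W_1=\frac{8W_2}\gamma,\quad t_*=\frac{20h}{c_*W_2}.
\]
Take $C_n$ so large that $\gamma c_*W_2\ge16A$ and $4At_*\le\beta/4$. In
the rest of this proof, multiplicative constants may depend on $n$. Note
that $\phi(CW_1)=T^{-o(1)}$.

{\it Step 1: a kick.} Add a particle
$z_1\in[-3h,-2h]\times[W_1,2W_1]$. Until it hits the molecule, all other
nearby particles have speed at most $4A$. It leaves with velocity at most
$-4W_2$, and gives the molecule a velocity in $[(1-\gamma)W_1/2,2W_1]$.

The molecule now runs into the particles on its right. As long as
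$\gamma V\ge16A$, each collision reduces $V$ by a factor of at most
$2/\gamma$. The particle leaves with velocity $v'\le3V$, and
$v'-V'\ge V/2$, so the molecule does not catch it again. Through the first
$2n$ collisions, $V\ge c_*W_1$.

{\it Step 2: the uncrowded case.} Suppose the rim is not crowded. Looking
only at the rim, choose $y_-<0<y_+$ such that the intervals
$[y_\pm-\beta,y_\pm+\beta]$ are empty and lie in $\{h<|x|<2h\}$. For
$|q'-y_-|\le\beta/4$ and $|V'|\le1$, let $\omega'=(q',V',\xi')$, where
$\xi'$ is $\xi$ without the points in $[y_-,y_+]$. Let $\Phi_0$ be the
average of $g^+(\omega')$ over $(q',V')$. Put $\Phi_0=0$ if the rim is
crowded. Then $\Phi_0$ depends neither on $(q,V)$ nor on the core.

Suppose the core is not crowded either. After the kick, the molecule ejects
all particles between itself and $y_+$. Add a second particle $z_2$, which
hits from the right within $\beta/4$ of $y_+$ and gives the molecule a
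velocity in $[-2W_2,-W_2]$. The set of such $z_2$ has $m$-measure at least
$c\beta\phi(CW_1)$. The molecule now moves left with speed at least
$c_*W_2$. It ejects the remaining particles of $[y_-,y_+]$, and does not
catch $z_1$.

Near $y_-$ its path crosses the free path which starts from $(q',V')$ at
time $0$. The crossing is within $\beta/2$ of $y_-$. There is exactly one
particle $z_3$, hitting from the left, which switches the molecule from the
first path to the second. If $t$ is the collision time and $w$ the velocity
of $z_3$, then $m(dz_3)=|w-V|\phi(w)\,dt\,dw$. The two paths differ by a
linear function of time, so (\ref{coll}) gives
\[
m(dz_3)=(1-\gamma)^{-2}\phi(w)\,dq'\,dV' .
\]
All this is over before time $t_*$. By then, particles with speed at most
$4A$ have moved by at most $\beta/4$. So no particle of $\xi'$ has been
touched.

Let $\tilde\omega=\omega+z_1+z_2+z_3$. The added particles have speeds in
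$[4A,CW_1]$. Each of $z_2$ and $z_3$ hits the molecule at an extreme
position of its path since time $0$. So none of the three lines meets the
trajectory between time $-u$ and its intended collision. At time $-u$ they
are in $\sI$. After the third collision, the added and the ejected
particles move away with speed at least $4A$. The molecule follows the
trajectory of $\omega'$, whose speed is at most $A+1$ up to time $u$. At
that time these particles are in $\sO$. Since $g$ is $\cA(\sB)$-measurable,
\[
g^-(\omega)-g^+(\omega')=(g^--g^+)(\tilde\omega).
\]
Square this, integrate over the admissible $(z_1,z_2,z_3)$, and use
Jensen's inequality. The added points are the only fast points of
$\tilde\omega$ with $|x|\le\lambda u|v|$. So in Mecke's formula each
$\tilde\omega$ is counted at most six times. By (\ref{flow}),
\begin{equation}\label{uncrowded}
\E\big[(g^--\Phi_0)^2;\ \mathcal N,\ |V|\le A,\ \hbox{nothing crowded}\big]
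\le h^{-C}\Delta .
\end{equation}

{\it Step 3: the crowded case.} Now there are more than $n/2$ points in
$[-3h,3h]$ on one side of $q$, say the right. Let $\tilde\omega=\omega+z_1$.
Consider the first $n/2$ particles ejected in Step 1. By the maximum
principle they are not hit again before time $u$, and at that time
$x/v\ge u/8$. They are ejected in $[-4h,4h]$ before time $t_*$. So
$S_u\tilde\omega\in E$, where $E$ is the event that there are $n/2$ points
in $\sO\cap\{|x|\le\lambda^{12}\}$ whose values of $x-vu$ are within $Ch$
of each other. This event is independent of $g$, and
\[
\E[g^2;E]=\mu(E)\le2\lambda^{12}(Ch)^{n/2-1}\le T^{-K}.
\]
We have
\[
g^-(\omega)^2\le2(g^--g^+)^2(\tilde\omega)+2(g^21_E)(S_u\tilde\omega).
\]
Integrate over $z_1$, and use Mecke's formula, (\ref{flow}) and
(\ref{kawasaki}). This gives
\begin{equation}\label{crowded}
\E\big[(g^-)^2;\ \mathcal N,\ |V|\le A,\ \hbox{core or rim crowded}\big]
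\le h^{-C}\Delta .
\end{equation}

By (\ref{uncrowded}) and the independence of the core,
$\E[\Phi_0^2;\mathcal N]\le h^{-C}$. The core is crowded with probability
at most $(2h)^n\le T^{-K}$, so this event contributes at most
$h^{-C}\Delta$ to $\E[\Phi_0^2;\mathcal N]$. Combining this with
(\ref{flow}), (\ref{uncrowded}) and (\ref{crowded}), we get
$\E[(g-\Phi_0)^2;\mathcal N,|V|\le A]\le h^{-C}\Delta$. By Jensen's
inequality, the lemma holds with $\Phi=\E[\Phi_0\,|\,\xi^\circ,\mathcal N]$.
\end{proof}

We now chain the cells together. The factor $r^2$ arises as it does for the
relaxation time of a lamplighter on a cycle \cite{HJ}.

\begin{lemma}\label{window}
There is a function $\bar\Phi$ of the moderate points with $|x|>4r$ such
that $\|\bar\Phi\|\le h^{-C}$ and
\[
\frac1r\int_{-4r}^{4r}\E\big[(g(q,V,\xi^\circ)-\bar\Phi)^2;\ |V|\le A\big]\,dq
\le h^{-C}r^2\Delta .
\]
\end{lemma}

\begin{proof}
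Let $N=\lceil4r/h\rceil$. For $|j|\le N$, let $\Phi_j$ be the translate of
$\Phi$ belonging to the cell $I_j=[(j-1)h,(j+1)h]$. Consecutive cells
overlap, so Lemma \ref{cell} gives $\|\Phi_j-\Phi_{j+1}\|^2\le h^{-C}\Delta$.

Let $\E_j$ denote integration over the points in $I_{-N}\cup\dots\cup I_j$,
with $\E_{-N-1}$ the identity. Put $\bar\Phi=\E_N\Phi_0$. Then
$f=\Phi_0-\bar\Phi$ is the orthogonal sum of the functions
$f_j=(\E_{j-1}-\E_j)\Phi_0$. Since $\Phi_j$ does not depend on the points
in $I_j$, we have $\E[\Phi_jf_j]=0$. Therefore
\begin{align*}
\|f\|^2&=\sum_j\E[(\Phi_0-\Phi_j)f_j]\\
&=\sum_{0\le i<N}\E\Big[(\Phi_i-\Phi_{i+1})\sum_{j>i}f_j\Big]
+\sum_{-N<i\le0}\E\Big[(\Phi_i-\Phi_{i-1})\sum_{j<i}f_j\Big].
\end{align*}
Each inner sum has norm at most $\|f\|$. Hence
$\|f\|^2\le N^2h^{-C}\Delta$. The same bound then holds for every
$\|\Phi_j-\bar\Phi\|^2$. It remains to sum Lemma \ref{cell} over the cells.
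\end{proof}

\begin{proof}[Proof of Proposition \ref{poincare}]
For $|y|\le r$ and $1\le j\le J$, let $\Theta_{j,y}$ be $\bar\Phi$
evaluated at the points $(x+juv-y,v)$, $(x,v)\in\xi$. It depends only on
the moderate points of $\xi$ with $|x|>r$, and $\|\Theta_{j,y}\|\le h^{-C}$.

Put $t=ju$. On $\cC$, every moderate line involved in a collision up to
time $t$ is, at time $t$, within $r$ of the origin. So $\Theta_{j,y}$ is
also $\bar\Phi$ evaluated at $\xi_t$ translated by $q=Q_t-y$, and
$|q|\le2r$. If $S_t\omega$ is calm, then $g(S_t\omega)$ does not change
when the fast points are deleted. Change variables from $y$ to $q$, and use
(\ref{kawasaki}), Lemma \ref{window} and (\ref{flow}). This gives
\[
\frac1{2r}\int_{-r}^r\sum_{j=1}^J
\E\big[(g-\Theta_{j,y})^2;\ \cC,\ S_{ju}\omega\hbox{ calm}\big]\,dy
\le h^{-C}r^2\Delta .
\]
Fix a $y$ for which the sum obeys this bound, and let $\Theta$ be a median
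of $\Theta_{1,y},\dots,\Theta_{J,y}$. On $\cC$ the calm indices form a
majority. So $|g-\Theta|$ is at most the maximum of $|g-\Theta_{j,y}|$ over
those indices, and $\E[(g-\Theta)^2;\cC]\le h^{-C}r^2\Delta$.

By (L2) and (L3), $\cC$ is determined by $V$, the fast points, and the
moderate points with $|x|\le r$. So it is independent of $\Theta$, and
$\E[\Theta^2;\cC^c]$ is negligible by Proposition \ref{cone}(b) with
$s_*=0$. Since $\|g-\bar g_r\|\le\|g-\Theta\|$, the proposition follows.
\end{proof}

\subsection{Bounds on the displacement near equilibrium}
The next two proofs use conservation laws, in the manner of \cite{SS,ST1}.
We may assume that $|V_t|\le\lambda$ for $|t|\le2T^2$.

\begin{proof}[Proof of Proposition \ref{memory}(a)]
Suppose $Q_{t'}-Q_{s'}>\lambda^2\sqrt{t'-s'}$ with $s'<t'$. Then
$t'-s'\ge\lambda^2$. Let $s=\lfloor s'\rfloor$, and let $s+t$ be an integer
at which $Q$ is largest among the integers of $[s,\lceil t'\rceil]$. Then
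\[
Q_{s+t}-Q_s\ge y:=\lambda^2\sqrt t/4,\qquad
\max_{[s,s+t]}Q\le Q_{s+t}+\lambda .
\]
Every point of $\xi_s$ with $v<0$ and $0<x<y+|v|t$ is hit during $[s,s+t]$.
At time $s+t$ it therefore satisfies $0\le x\le\lambda+v^+t$. These two
regions have measures $t/\sqrt{2\pi}+y/2$ and $t/\sqrt{2\pi}+\lambda$. By
almost invariance and Poisson tail bounds, the probability that the second
holds at least as many points as the first is at most
$Ce^{-cy^2/(t+y)}+\ngl$. This is negligible. Sum over the integers $s$ and
$t$, and use reflection.
\end{proof}

Set
\[
\kappa_\pm(v)=\frac12\sgn v\pm\frac v{\sqrt8},\qquad
\sigma_\pm^2=\int\kappa_\pm^2|v|\phi\,dv=\frac1{\sqrt{2\pi}}\pm\frac1{\sqrt8}.
\]
We will need the numerical fact
\begin{equation}\label{ratio}
\frac{\sigma_+}{\sigma_-}=\Big(\frac{2+\sqrt\pi}{2-\sqrt\pi}\Big)^{1/2}>4.07 .
\end{equation}

\begin{lemma}\label{decomp}
Let $T^{0.01}\le t\le T$. Off a negligible event,
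\[
Q_t=\sum_{\substack{(x,v)\in\xi\\ -t\le x/v<0}}\kappa_+(v)
+\sum_{\substack{(x,v)\in\xi_t\\ 0<x/v\le t}}\kappa_-(v)+O(\lambda^Ct^{1/4}).
\]
For a Poisson configuration, the two sums are centered, with variances
$\sigma_+^2t$ and $\sigma_-^2t$.
\end{lemma}

\begin{proof}
Consider the particles which collide during $[0,t]$. Sum
$-\frac12\sgn x+v/\sqrt8$ over them at time $0$, and sum
$\frac12\sgn x-v/\sqrt8$ over them at time $t$. Particles keep their side
and collisions conserve momentum, so the two sums add up to $O(\lambda)$.

At time $0$ these particles are the points with $x$ between the minimum and
the maximum of $Q_s-vs$ over $[0,t]$. By (\ref{holder}), the ends of this
interval are within $e(v)=\min\{\lambda^4/|v|,\lambda^2\sqrt t\}$ of $0$
and of $Q_t-vt$. Note that $\int e\,\phi\,dv\le\lambda^6$.

Off a negligible event, the following hold for all integers
$|y|\le\lambda^2\sqrt t+1$. The points within $e(v)+1$ of $x=0$ or of
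$x=y-vt$ contribute $O(\lambda^C)$ to the sums. So do the points with
$|v|\le2\lambda^2/\sqrt t$ and $|x|\le C\lambda^2\sqrt t$. Moving the end
of the interval from $-vt$ to $y-vt$ changes the sum of $\kappa_+$ by
\[
-y\int\kappa_+(v)\sgn v\,\phi(v)\,dv+O(\lambda^Ct^{1/4}).
\]
All three are Poisson tail bounds. Take $y=\lfloor Q_t\rfloor$. The
remaining points have $\sgn x=-\sgn v$. So our sum at time $0$ equals the
first sum of the lemma minus $Q_t\int\kappa_+\sgn v\,\phi\,dv$, up to the
stated error.

At time $t$ the ends are near $0$ and $vt-Q_t$. By almost invariance, the
same argument applies with $\kappa_-$. Finally,
$\int(\kappa_++\kappa_-)\sgn v\,\phi\,dv=1$.
\end{proof}

\begin{lemma}\label{measurable}
Let $0\le t\le T_1$. Let $\sD$ be a set of lines such that
$x/v+t-\lambda^3\sqrt t\ge-\tau$ whenever $(x,v)\in\sD$ and $|v|>1/\lambda$.
Off a negligible event, $(V,\xi\cap\sD)$ and the trajectory on $[0,t+1]$
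coincide with functions of $(V_t,\xi_t\cap\sP)$. This applies to
$\sD=\sB_0$, and to $\sD=\sP$ when $t\ge\lambda^6$.
\end{lemma}

\begin{proof}
Use coordinates at time $t$. By (\ref{holder}) and the time reversal of
(\ref{parabola}), all lines which meet the trajectory on $[0,t+1]$ are in
$\sP$. So (L2) recovers the trajectory. Along a line, $x/v$ changes by
$t-Q_t/v$ between times $0$ and $t$. Thus the lines of $\sD$ are in $\sP$
at time $t$, and (L3) recovers $\xi\cap\sD$.
\end{proof}

\subsection{Bounds on persistence}
The next lemma says that the lines of $\sB_1$ can hardly predict that the
molecule will stay on one side for a long time. It is essential that the
exponent in the last term exceeds $1/2$.

\begin{lemma}\label{persist}
Let $E$ be the event that $Q_t\ge-\sqrt t/\lambda$ for all
$t\in[T^{0.01},T^{0.98}]$. There is a $\delta_0>0$ such that for every
$\cA(\sB_1)$-measurable $H$ with $0\le H\le1$,
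\[
\E[H;E]\le T^{-\delta_0}\,\E H+T^{-0.51}.
\]
\end{lemma}

\begin{proof}
Let $t_j=4^jT^{0.01}$ for $0\le j\le N=\lfloor0.97\lambda/\log4\rfloor$.
Apply Lemma \ref{decomp} on $[t_{j-1},t_j]$. Let $X_j$ and $Z_j$ be its two
sums, restricted to the points with
\[
|v|>1/\lambda,\qquad \tau<|x/v|\le t_j-t_{j-1}-\lambda^4\sqrt{t_j}.
\]
Under $\mu$, the omitted parts are centered Poisson sums with variance
$O(t_j/\lambda^2)$. So they are $O(\lambda^{-1/4}\sqrt{t_j})$ off a
negligible event.

By Lemma \ref{measurable}, off a negligible event $H,X_1,\dots,X_{j-1}$ are
functions of $(V_{t_{j-1}},\xi_{t_{j-1}}\cap\sP)$. The variable $X_j$
depends only on the other points of $\xi_{t_{j-1}}$. By almost invariance,
the law of $(H,X_1,\dots,X_N)$ is within $1/T$ in total variation of a
product law. Its factors are the law of $H$ and the laws of the
corresponding Poisson sums. By time reversal, the same holds for
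$(Z_1,\dots,Z_N)$. We claim nothing about the joint law of the two vectors.

Complete these independent Poisson sums with independent copies of the
omitted parts. Then apply the theorem of Koml\'os, Major and Tusn\'ady
\cite{KMT}. It states that a sum of $k$ centered i.i.d.\ variables with an
exponential moment can be coupled with a Gaussian of the same variance, so
that their difference exceeds $C\log k+x$ with probability at most
$Ce^{-cx}$. On an enlarged space we obtain standard Gaussian vectors
$\alpha,\zeta\in\mathbb R^N$, with $\alpha$ independent of $H$, such that
with probability at least $1-C/T$,
\[
Q_{t_j}-Q_{t_{j-1}}=\sqrt{t_j-t_{j-1}}\,
\big(\sigma_+\alpha_j+\sigma_-\zeta_j+O(\lambda^{-1/4})\big),
\qquad 1\le j\le N .
\]
Define
\[
l_j(\alpha)=\frac{\sqrt3}2\sum_{i=1}^j2^{i-j}\alpha_i,\qquad
f(\alpha)=\Big(\sum_{\sqrt\lambda\le j\le N}\big(l_j(\alpha)^+\big)^2\Big)^{1/2}.
\]
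By Young's inequality, $f$ is $\sqrt3$-Lipschitz. By Gaussian concentration
\cite[Theorem 5.6]{BLM}, each of the events $\pm(f-\E f)\ge x$ has
probability at most $e^{-x^2/6}$. As $l_j(\alpha)$ has variance $1-4^{-j}$,
it follows that $\E f=(1+o(1))\sqrt{N/2}$.

On $E$, the above approximation and (\ref{holder}) give
$\sigma_+l_j(\alpha)+\sigma_-l_j(\zeta)\ge-o(1)$, uniformly in
$j\ge\sqrt\lambda$. Hence
\[
\sigma_-f(\zeta)\ge\sigma_+f(-\alpha)-o(\sqrt N).
\]
By (\ref{ratio}), either $f(-\alpha)\le0.99\sqrt{N/2}$ or
$f(\zeta)\ge4.02\sqrt{N/2}$. The first event is independent of $H$ and has
probability at most $e^{-cN}$. The second requires a deviation of at least
$3\sqrt{N/2}$. Its probability is at most $e^{-3N/4}\le T^{-0.52}$.
\end{proof}

\subsection{Bounds on the memory}
Put $\Psi=\E[G\,|\,\cA(\sP)]$. By (\ref{parabola}),
$\sD_+\cap\sP\subset\sB_1$. So $\Psi$ is $\cA(\sB_1)$-measurable, and
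$\Psi_0=\E[\Psi\,|\,\cA(\sB_0)]$. For $0\le t\le T_1$, off a negligible
event,
\begin{equation}\label{cocycle}
G=b_t+e^{-t/T}\,G\circ S_t+\ngl,\qquad
b_t=T^{-1/2}\int_0^te^{-s/T}V_s\,ds .
\end{equation}

\begin{lemma}\label{influence}
For every $\epsilon>0$,
\[
\E\Var(\Psi\,|\,\xi)+\int_{|x|\le2\lambda}\|\nabla_z\Psi\|^2\,m(dz)
\le T^{-1+\epsilon}.
\]
\end{lemma}

\begin{proof}
Let $\Psi'=b_u+e^{-u/T}\Psi\circ S_u$. By (\ref{cocycle}), $G-\Psi'$ equals
$e^{-u/T}(G-\Psi)\circ S_u$ up to a negligible error in $L^2$. By Lemma
\ref{measurable}, off a negligible event $\Psi'-\Psi$ is a function of
$(V_u,\xi_u\cap\sP)$. By almost invariance, these two differences are
orthogonal up to $O(T^{-2})$. Hence
\[
\|\Psi'-\Psi\|^2=(1-e^{-2u/T})\|G-\Psi\|^2+O(T^{-2})\le\lambda^C/T .
\]
Since $\|b_u\|^2\le\lambda^C/T$, we get $\|U_u\Psi-\Psi\|^2\le\lambda^C/T$.
Also $\E[\Psi^2;\cC^c]$ is negligible. Proposition \ref{poincare} with
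$r=\lambda^{15}$ gives
\[
\|\Psi-\bar\Psi_r\|^2\le T^{-1+\epsilon/2}.
\]
This bounds the first term. For the second, note that
$\nabla_z\bar\Psi_r=0$ when $|x|\le2\lambda$. By Mecke's formula, the
integral is at most $2\E[(N+4\lambda)(\Psi-\bar\Psi_r)^2]$, where $N$ is
the number of points with $|x|\le2\lambda$. Off a negligible event,
$N\le\lambda^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{memory}(b)]
Since $V$ and $\xi$ are independent, the Poincar\'e inequality for $\xi$
gives
\[
\Var\Psi_0\le\E\Var(\Psi_0\,|\,\xi)+\mathcal I,
\]
where
\[
\mathcal I=\int_{\sB_0}\|\nabla_z\Psi_0\|^2\,m(dz)
=\int_{\sB_0}\E[\nabla_z\Psi_0\,\nabla_zG]\,m(dz).
\]
The first term is at most $T^{-1+\epsilon}$, by Jensen's inequality and
Lemma \ref{influence}. In estimating $\mathcal I$ we may discard negligible
events for $\omega$. By Mecke's formula we may do the same for $\omega+z$.
We may also assume that $z$ has speed at most $\lambda$.

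If the line $z$ does not meet the trajectory of $\omega$ by time $T_1$,
then $\nabla_zG=0$. Otherwise, let the first meeting be in $(k,k+1]$, with
$k$ an integer. Put $\omega'=S_k\omega$ and $z'=(x',v)=(x+vk-Q_k,v)$. Then
$|x'|\le2\lambda$. By (L1) and (\ref{cocycle}),
\[
\nabla_zG(\omega)=e^{-k/T}\,\nabla_{z'}G(\omega')+\ngl .
\]
For fixed $k$, change variables from $(\omega,z)$ to $(\omega',z')$. This
preserves $\mu\otimes m$ in the sense of almost invariance. Let
$H_k(\omega',z')$ equal $\nabla_z\Psi_0(\omega)$ if $z\in\sB_0$ and the
first meeting is in $(k,k+1]$, and zero otherwise.

By Lemma \ref{measurable}, off a negligible event $H_k(\cdot,z')$ is
$\cA(\sP)$-measurable. Since $z'\in\sP$, we may replace $\nabla_{z'}G$ by
its conditional expectation $\nabla_{z'}\Psi$. Moreover,
\[
\sum_{k\le T_1}\int_{|x'|\le2\lambda}\E[H_k^2]\,m(dz')\le2\mathcal I+\ngl .
\]
The Cauchy--Schwarz inequality now yields
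\begin{equation}\label{hit}
\mathcal I\le C\sum_{k\le T_1}\int_{|x'|\le2\lambda}
\E\big[(\nabla_{z'}\Psi)^2;\ H_k\ne0\big]\,m(dz')+\frac CT .
\end{equation}
By Lemma \ref{influence}, the terms with $k\le T^{0.99}$ add up to at most
$CT^{-0.01+\epsilon}$.

Let $k>T^{0.99}$ and $H_k\ne0$. From $|xv|\le\lambda^7$ and (\ref{holder})
we get $v^2k\le2\lambda^2|v|\sqrt k+\lambda^7$. So
$|v|\le\lambda^4/\sqrt k$. Also, the line $z'$ does not meet the trajectory
of $\omega'$ during $[-k,0]$. If $x'<0$, this implies
\[
Q_{-t}(\omega')>-2\lambda-\lambda^4t/\sqrt k\ge-\sqrt t/\lambda
\qquad\hbox{for }T^{0.01}\le t\le T^{0.98}.
\]
The case $x'>0$ is symmetric. The set $\sB_1$ is invariant under time
reversal and reflection. So Lemma \ref{persist} applies to
$(\nabla_{z'}\Psi)^2/(C\lambda^4)$. The remaining terms of (\ref{hit})
therefore add up to at most
\[
CT_1T^{-\delta_0}T^{-1+\epsilon}
+\lambda^C\,T^{-0.51}\sum_{1\le k\le T_1}k^{-1/2}
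\le\lambda^C\big(T^{-\delta_0+\epsilon}+T^{-0.01}\big).
\]
Choosing $\epsilon$ small finishes the proof.
\end{proof}

\section{Construction of the dynamics}\label{construction}

Here we prove Proposition \ref{dyn}. The argument is standard; see
\cite[Chapter 4]{CIP} for hard spheres, and \cite{SS,ST1} for this model
with $F=0$.

First put the system on a circle of length $2L$. We keep the points of
$\xi$ with $|x|\le L$, and measure positions from the molecule. For a given
number of particles, free motion and collisions preserve Lebesgue measure.
Grazing and simultaneous collisions arise only from a null set. The kinetic
energy changes by $FQ_t$, so it is bounded on bounded time intervals.

Consider the collision states from which collisions accumulate within unit
time while the energy stays below a given level. They form a set of finite
flux measure, which the collision map sends into itself. By Poincar\'e
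recurrence, the flight times have infinite sum almost everywhere on this
set. So the set is null, and the flow is defined almost everywhere. The
Gibbs density is the exponential of minus the kinetic energy, up to a
constant. Hence for $t,y>0$, on the circle,
\begin{equation}\label{finite}
\E\Big[H\circ S_t;\ \sup_{[0,t]}|V|\le y\Big]
=\E\Big[He^{-FQ_{-t}};\ \sup_{[-t,0]}|V|\le y\Big].
\end{equation}

Now suppose that $|V|\le y$, and that $\xi$ has no point with $|v|>y$ and
$|x|\le t(2|v|+t)$. This fails with probability at most
$C(1+t)^2e^{-y^2/4}$. By the maximum principle, up to time $t$ the molecule
meets no particle with initial speed above $y$, and $|V_s|\le y+|F|t$. The
same holds backward in time. Only finitely many particles can then take
part, and the trajectory on $[-t,t]$ does not depend on $L$ once $L$ is
large. This defines the flow on the line and proves (\ref{vtail}).

For bounded local $H$, the integrands in (\ref{finite}) are bounded and
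converge in probability as $L\to\infty$. Letting $L\to\infty$ and then
$y\to\infty$ gives (\ref{kawasaki}) for such $H\ge0$, and hence for all
$H\ge0$. Negative $t$ follows by time reversal.

Finally, let $F=0$. Almost surely the finitely many collisions in $[0,t]$
are simple and transversal, and none occurs at time $t$. So $V_t$ is almost
surely continuous in $F$ at $F=0$. By (\ref{vtail}), so is $\E[V_0V_t]$.

\end{document}
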